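\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\wto}{\rightharpoonup}

\title[Closed elastic shells in three-dimensional fluids]{Unrestricted deformations of closed elastic shells interacting with three-dimensional fluids}
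\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a closed elastic shell that moves freely in a three-dimensional incompressible Navier--Stokes fluid. The shell has inertia and no viscosity. Its energy is the sum of the Helfrich bending energy and a convex function of the local change of area. Nothing is linearized and no regularizing term is added. For all data of finite energy we construct weak solutions, free of defect measures, in which the shell is an embedded surface at every instant. They exist until the shell meets itself or the wall of the container. In the whole space and below the Li--Yau energy threshold they exist for all times. We treat both a shell between two fluids and a shell that encloses a single fluid.
\end{abstract}

\maketitle

\section{Introduction}

A thin structure carried by a viscous flow, such as a vesicle in blood plasma, bends, stretches and travels. Most of the theory of weak solutions for fluid-structure interaction assumes instead that the structure moves along one prescribed direction. Under this restriction much is known. Weak solutions exist for linear and nonlinear Koiter shells in three dimensions \cite{LR,MS}, and global solutions without contact have recently been obtained for an undamped beam in two dimensions \cite{Liu}.

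Kampschulte, Schwarzacher and Sperone \cite{KSS} removed the restriction for a beam in a two-dimensional fluid. Their energy contains an additional second gradient term, which keeps the beam injective. At the end of their paper they point to shells in three-dimensional fluids, and name local injectivity as the obstacle. In three dimensions, weak solutions with vector-valued displacements are known for linear structures, either under a Lipschitz assumption on the displacement \cite{CGM} or with structural damping \cite{CMT}. For geometrically exact shells and membranes there are strong solutions for short times \cite{CCS,CS,KL,ALP} and, in the absence of inertia, near stable equilibria \cite{Len}. Weak solutions are also available when the shell is replaced by a phase field \cite{DLL}. We know of no existence result for finite energy data that couples a sharp, geometrically exact shell to the three-dimensional Navier--Stokes equations.

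We prove such a result here (Theorems \ref{thm:main} and \ref{thm:one}). The elastic energy is of the type studied by Cheng, Coutand and Shkoller \cite{CCS}. It is also a natural counterpart for surfaces of the energy of curves proposed in \cite[Section 7]{KSS}, with the regularizer deleted. The model has the following features.
\begin{enumerate}
\item The shell is a closed surface of any genus. It moves in all directions, and both its normal and its tangential velocity are coupled to the fluid. It need not be a graph over a reference surface.
\item The energy is frame indifferent. It penalizes bending, stretching and compression, and contains no further derivatives. As is usual for lipid membranes, there is no resistance to in-plane shear.
\item The shell may carry mass, and all dissipation takes place in the fluid.
\end{enumerate}
If the energy is less than twice the bending energy of a round sphere, a free shell never collides with itself and our solutions are global. This regime is not a perturbation of an equilibrium. It includes shells of every genus, and spherical shells that are deflated to an arbitrarily small volume.

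There are two main difficulties. The first is that the bending energy is scale invariant. A bound on it gives neither Lipschitz graphs nor a length below which the shell is injective. The second is that the elastic stress is a nonlinear function of curvature and density, which the energy bounds only in $L^1$. Both quantities must therefore converge strongly. Since the shell is undamped and the fluid has inertia, this cannot be read off from an elliptic equation at fixed times. We use three tools.
\begin{itemize}
\item \textbf{A multiplier for the curvature.} We test the equation with the convolution of the mean curvature measure of the shell with a solenoidal kernel in $\R^3$. The bending force then produces a fractional Sobolev norm of the mean curvature (Proposition \ref{prop:normal}). That the viscosity of the fluid can regularize an undamped shell was shown by Muha and Schwarzacher \cite{MS}, using difference quotients in a reference configuration. Our test function needs no reference configuration and no extension operator.
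\item \textbf{A multiplier for the density.} A second family of solenoidal fields, almost tangential to the shell, measures the correlation of tension and density scale by scale (Proposition \ref{prop:tangential}). Its role is that of the pressure multipliers in Lions' theory of compressible fluids \cite{Lions}.
\item \textbf{Injectivity from the energy inequality.} We work in a regime where the energy in each ball of a fixed radius is small, as in the theory of the Willmore flow. There the shell has bi-Lipschitz conformal charts \cite{MSv,BZ}. The energy inequality alone keeps approximate solutions in this regime for a uniform time. If energy concentrates later we restart, in the spirit of \cite{Struwe}.
\end{itemize}

Section \ref{sec:concept} describes the problem and states the results. Section \ref{sec:geo} contains the geometric estimates and the two multipliers. Approximate solutions are built in Section \ref{sec:relax}. Theorems \ref{thm:main} and \ref{thm:one} are proved in Sections \ref{sec:proof} and \ref{sec:one}, and Section \ref{sec:outlook} lists what remains open.

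\section{Concept of solutions and main results}\label{sec:concept}

\subsection{Description of the problem}
Let $\Omega$ be $\R^3$ or a bounded Lipschitz domain in $\R^3$. The shell is a closed connected surface $\Gamma\subset\Omega$. It encloses a region $\Omega_-$ with characteristic function $\chi$, and $\Omega_+=\Omega\setminus\overline{\Omega_-}$. The fluid density $\rho$ and viscosity $\mu$ take the constant values $\rho_\pm,\mu_\pm$ in $\Omega_\pm$.

We write $S=S_\Gamma$ for the area measure of $\Gamma$, $n$ for the normal pointing into $\Omega_+$, and
\[
P=I-n\otimes n,\qquad A=-\nabla_\Gamma n,\qquad H=\operatorname{tr}A,\qquad \bH=Hn .
\]
For smooth $g$ on $\R^3$ one has
\begin{equation}\label{eq:ibp}
\int\nabla_\Gamma g\,dS=-\int g\,\bH\,dS,\qquad \Delta_\Gamma g=P:\nabla^2g+\bH\cdot\nabla g,\qquad \nabla\chi=-nS .
\end{equation}
The material of the shell has a relative density $\vartheta>0$, the reciprocal of the factor by which area has been stretched. Its mass per unit area is $\rho_s\vartheta$. The elastic energy is
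\[
\E(\Gamma,\vartheta)=\int e\,dS,\qquad e=\frac\kappa2(H-H_0)^2+\psi(\vartheta),
\]
where $\kappa>0$ and $H_0\in\R$ are constants. We assume throughout that $\psi\in C^\infty(0,\infty)$ is nonnegative and that
\begin{equation}\label{eq:psi}
C^{-1}(\vartheta^\gamma+\vartheta^{-\gamma})\le\vartheta^2\psi''(\vartheta)\le C(\vartheta^\gamma+\vartheta^{-\gamma})\qquad\text{for some }\gamma>16 .
\end{equation}
On a compact range of densities this asks only for $\psi''>0$. The tension is $\sigma=\psi-\vartheta\psi'$. From \eqref{eq:psi} we get
\begin{equation}\label{eq:sigma}
1+\psi\simeq\vartheta^\gamma+\vartheta^{-\gamma},\qquad|\sigma|\le C(1+\psi),\qquad-\sigma'\simeq\vartheta^{\gamma-1}+\vartheta^{-\gamma-1},\qquad 1\le C(\vartheta+\psi).
\end{equation}
In particular the area $|\Gamma|$ is bounded by the energy and the total mass $\int\vartheta\,dS$.

If the shell is displaced with velocity $q$, then $H$, $dS$ and $\vartheta$ change at the rates $n\cdot\Delta_\Gamma q-2A:\nabla q$, $\dv_\Gamma q\,dS$ and $-\vartheta\dv_\Gamma q$. Since $\int n\cdot\Delta_\Gamma q\,dS=\int A:\nabla q\,dS$, the first variation of the energy is
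\begin{equation}\label{eq:var}
\E'[q]=\int\big(\kappa\,\bH\cdot\Delta_\Gamma q+Q:\nabla q+\sigma\dv_\Gamma q\big)\,dS,\qquad Q=\kappa(H_0-2H)A+\frac\kappa2(H-H_0)^2P .
\end{equation}

The velocity $u$ is continuous across $\Gamma(t)$, transports the shell, and vanishes on $\partial\Omega$. Let $\varepsilon(u)$ be its symmetric gradient and $\mathbb T=2\mu\varepsilon(u)-pI$. With a dot for the material derivative and a body force $f$, the equations are
\begin{equation}\label{eq:strong}
\begin{aligned}
&\rho\,\dot u=\dv\mathbb T+\rho f,\qquad\dv u=0&&\text{in }\Omega_\pm(t),\\
&\dot\vartheta+\vartheta\dv_\Gamma u=0&&\text{on }\Gamma(t),\\
&\rho_s\vartheta\,\dot u=(\mathbb T_+-\mathbb T_-)n+\nabla_\Gamma\sigma+\sigma\bH\\
&\qquad\qquad-\kappa\Big(\Delta_\Gamma H+(H-H_0)|A|^2-\tfrac12H(H-H_0)^2\Big)n&&\text{on }\Gamma(t).
\end{aligned}
\end{equation}

\subsection{Weak solutions and the energy inequality}
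The density of a measure $S$ at $x$ is $\Theta(x)=\lim_{r\to0}S(B_r(x))/(\pi r^2)$. It counts the sheets through $x$.

\begin{definition}
A \emph{state} is a pair $(\Gamma,\vartheta)$ with the following properties. The set $\Gamma\subset\Omega$ is compact and connected, and it is the support of an integral $2$-varifold with mean curvature in $L^2$ and with $\Theta=1$ at every point of $\Gamma$. The function $\vartheta$ is positive $S$-almost everywhere, and $\psi(\vartheta)\in L^1(S)$.
\end{definition}

Every closed connected embedded $C^2$ surface is allowed. Conversely, by Proposition \ref{prop:gmt}(3) below, $\Gamma$ is a closed embedded surface with bi-Lipschitz $W^{2,2}$ charts. Hence $\Omega_\pm$, $n$ and $A\in L^2(S)$ are defined, \eqref{eq:ibp} holds, and \eqref{eq:var} makes sense for smooth $q$.

Let $\D$ be the space of solenoidal fields in $C_c^\infty(\Omega;\R^3)$ and $V$ its closure in $H^1$. Fields in $V$ have traces on $\Gamma$, see \eqref{eq:trace}. The mass measure and the total energy are
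\[
m=\rho\,dx+\rho_s\vartheta S,\qquad E=\frac12\int|u|^2\,dm+\E(\Gamma,\vartheta).
\]
We denote by $\Hc(m)$ the closure of $\D$ in $L^2(m)$. \emph{Data of finite energy} consist of a state $(\Gamma_0,\vartheta_0)$, a velocity $u_0\in\Hc(m_0)$ and a force $f\in L^2_{loc}([0,\infty);L^2(\Omega))$. An arbitrary $u_0\in L^2(m_0)$ can be replaced by its projection onto $\Hc(m_0)$, which is all that the momentum equation sees.

\begin{definition}\label{def:weak}
A \emph{weak solution} on $[0,T)$ is a measurable family of states $(\Gamma(t),\vartheta(t))$ and velocities $u(t)\in\Hc(m(t))$, equal to the data at $t=0$, such that the following hold.
\begin{enumerate}
\item For almost every $t$, the velocity $u(t)$ is given by a field in $V$ and its trace. On compact subintervals of $[0,T)$ the energy is bounded and the surfaces stay in a bounded set.
\item For all $t<T$, all $\varphi\in C_c^\infty([0,\infty)\times\R^3)$ and all solenoidal $q\in C_c^\infty([0,\infty)\times\Omega;\R^3)$,
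\begin{align}
\Big[\int\chi\varphi\,dx\Big]_0^t&=\int_0^t\!\!\int\chi\,(\partial_t\varphi+u\cdot\nabla\varphi)\,dx\,dt',\label{eq:w1}\\
\Big[\int\vartheta\varphi\,dS\Big]_0^t&=\int_0^t\!\!\int\vartheta\,(\partial_t\varphi+u\cdot\nabla\varphi)\,dS\,dt',\label{eq:w2}\\
\Big[\int u\cdot q\,dm\Big]_0^t&=\int_0^t\Big(\int u\cdot(\partial_tq+u\cdot\nabla q)\,dm+\int\big(\rho f\cdot q-2\mu\varepsilon(u):\nabla q\big)dx-\E'[q]\Big)dt'.\label{eq:w3}
\end{align}
\item For all $t<T$,
\begin{equation}\label{eq:energy}
E(t)+\int_0^t\!\!\int2\mu|\varepsilon(u)|^2\,dx\,dt'\le E(0)+\int_0^t\!\!\int\rho f\cdot u\,dx\,dt'.
\end{equation}
\end{enumerate}
We call $T<\infty$ a \emph{collision time} if every weak-$*$ accumulation point of $S_{\Gamma(t)}$ as $t\uparrow T$ has a point of density at least two, or has a support that meets $\partial\Omega$.
\end{definition}

For smooth solutions, \eqref{eq:w1}--\eqref{eq:w3} are obtained from \eqref{eq:strong} by the transport theorem and integration by parts. The test functions do not depend on the solution, and their values on the shell point in all directions.

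\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $\rho_\pm,\mu_\pm>0$ and $\rho_s\ge0$. For all data of finite energy there are $T\in(0,\infty]$ and a weak solution on $[0,T)$ with the following properties.
\begin{enumerate}
\item Either $T=\infty$, or $T$ is a collision time.
\item For almost every $t$, the shell $\Gamma(t)$ is an embedded surface of class $C^{1,1/8}$.
\item If $\Omega=\R^3$, $H_0=0$, $f=0$ and $E(0)<16\pi\kappa$, then $T=\infty$.
\end{enumerate}
\end{theorem}

The second result concerns a fluid that is contained by the shell alone.

\begin{theorem}\label{thm:one}
The conclusions of Theorem \ref{thm:main} also hold if $\Omega=\R^3$, $\rho_+=\mu_+=0$ and $\rho_-,\mu_-,\rho_s>0$.
\end{theorem}

A round sphere has bending energy $8\pi\kappa$ when $H_0=0$. If $\psi(1)=0$, then (3) applies to every surface with Willmore energy $\frac14\int H^2<8\pi$ that is released from rest with $\vartheta_0=1$. Such surfaces exist for every genus \cite{Kusner} and, among spheres, for every isoperimetric ratio \cite{Schygulla}.

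\section{Analysis on surfaces of finite energy}\label{sec:geo}

We fix once and for all
\[
s\in\big(\max\{\tfrac18,\tfrac4\gamma\},\tfrac14\big),\qquad p_s=\frac2{1-s}.
\]
Constants $c,C$ depend only on $s$ and on the material laws. Constants $C_*$ may also depend on bounds for the energy and the area, and on the radius $R$ introduced below. Norms $\|\cdot\|_p$ are taken in $L^p(S)$. For a function $g$ on $\Gamma$ we set
\[
[g]_s^2=\iint\frac{|g(x)-g(y)|^2}{|x-y|^{2+2s}}\,dS_x\,dS_y,\qquad\osc_rg(x)=\Big(r^{-2}\int_{B_r(x)}|g-g(x)|^2\,dS\Big)^{1/2}.
\]

\subsection{Compactness and approximation of states}
We use the following known results.

\begin{proposition}\label{prop:gmt}
Let $S$ be the weight of a compactly supported integral $2$-varifold in $\R^3$ with $\bH\in L^2(S)$.
\begin{enumerate}
\item \textup{(\cite{LY,Simon}, \cite[Appendix A]{KS})} The density exists everywhere and is at least one on $\supp S$. For $r<R$,
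\begin{gather}
r^{-2}S(B_r(x))\le\tfrac32R^{-2}S(B_R(x))+C\int_{B_R(x)}|\bH|^2dS,\label{eq:mono}\\
S(B_r(x))\le Cr^2\int|\bH|^2dS,\qquad\Theta(x)\le\frac1{16\pi}\int|\bH|^2dS.\label{eq:LY}
\end{gather}
\item \textup{(\cite{Allard,White})} Any sequence of integral varifolds with locally bounded mass and first variation subconverges to an integral varifold. If the associated flat chains modulo two have no boundary, the same is true for the limit.
\item \textup{(\cite[Theorem 1.1]{BZ}, rescaled and recentred; see also \cite{Toro,MSv})} For each small $\delta_1>0$ there is $\delta'>0$ with the following property. If $x\in\supp S$, $S(B_R(x))\le(1+\delta')\pi R^2$ and $\int_{B_R(x)}|\bH|^2dS\le\delta'$, then there is a conformal map $\eta$ from the disc $D_{R/2}\subset\R^2$ into $\supp S$ such that $\eta(0)=x$,
\[
(1-\delta_1)|z-z'|\le|\eta(z)-\eta(z')|\le(1+\delta_1)|z-z'|,\qquad\|\nabla^2\eta\|_{L^2}\le\delta_1,
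\]
and $\supp S\cap B_r(x)\subset\eta(D_{2r})$ for all $r\le R/4$.
\end{enumerate}
\end{proposition}

By \eqref{eq:mono} each unit ball centred on $\Gamma$ carries a definite amount of $\int(1+H^2)dS$. As $\Gamma$ is connected, $\operatorname{diam}\Gamma\le C_*$. By \eqref{eq:LY} and the inequality of Meyers and Ziemer \cite{MZ}, $\int|g|\,dS\le C_*\int|\nabla g|\,dx$ for compactly supported $g$. Apply this to $|u|^4$, and to cut-offs of $|u|^2$ and of $|u-\mathrm{const}|^2$. With the Sobolev and Poincar\'e inequalities we obtain
\begin{equation}\label{eq:trace}
\|u\|_4\le C_*\|u\|_{H^1(\R^3)},\quad\|u\|_2^2\le C_*\|u\|_{L^2(B)}\|u\|_{H^1(B)},\quad\|\osc_ru\|_2\le C_*r^{1/2}\|\nabla u\|_{L^2(\R^3)},
\end{equation}
where $B$ is any ball containing the unit neighbourhood of $\Gamma$.

\begin{definition}
Let $0<R\le1$. A state is \emph{$R$-regular} if for all $x\in\Gamma$
\[
\dist(x,\partial\Omega)\ge R,\qquad S(B_R(x))\le(1+\delta_0)\pi R^2,\qquad\int_{B_R(x)}(1+e)\,dS\le\delta_0 .
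\]
It is \emph{strictly $R$-regular} if these inequalities are strict and hold for closed balls.
\end{definition}

Note that $H^2+\vartheta^\gamma+\vartheta^{-\gamma}+|\sigma|\le C(1+e)$. An $R$-regular state therefore has charts as in Proposition \ref{prop:gmt}(3), with $\delta_1\to0$ as $\delta_0\to0$. The number $\delta_0>0$ will be subject to finitely many smallness conditions that involve only constants $c,C$. It is thus independent of the data.

We say that states $(\Gamma_k,\vartheta_k)$ of bounded energy \emph{converge} to $(\Gamma,\vartheta)$ if $\Gamma_k\to\Gamma$ in Hausdorff distance, $\chi_k\to\chi$ in $L^1$, and $S_k\wto S$, $\vartheta_kS_k\wto\vartheta S$ as measures. In this case the varifolds converge by Proposition \ref{prop:gmt}(2), so that $(\bH_k-H_0n_k)S_k\wto(\bH-H_0n)S$. Lower semicontinuity of convex functionals of measures \cite[Theorem 2.34]{AFP} gives
\begin{equation}\label{eq:lsc}
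\int_Ue\,dS\le\liminf_k\int_Ue_k\,dS_k\qquad\text{for all open }U .
\end{equation}
If also $\E(\Gamma_k,\vartheta_k)\to\E(\Gamma,\vartheta)$, we speak of convergence \emph{in energy}.

\begin{lemma}\label{lem:compact}
Let $(\Gamma_k,\vartheta_k)$ be states in a fixed bounded set, with bounded energy and area, and with enclosed volume bounded below. Suppose that $S_k\wto S_*$, that $\supp S_*\subset\Omega$, and that $S_*$ has density less than two everywhere. Then a subsequence converges to a state.

If all $(\Gamma_k,\vartheta_k)$ are $R$-regular, the conditions on $S_*$ hold automatically and the limit is $R$-regular.
\end{lemma}

\begin{proof}
The measure $S_*$ is nonzero by the isoperimetric inequality. It is the weight of an integral varifold with $\bH\in L^2$ and without boundary modulo two. A tangent cone at $x\in\Gamma:=\supp S_*$ is stationary and integral, and again has no boundary modulo two. Its link is a stationary geodesic net with integer multiplicities \cite{AA}, and the multiplicities at each vertex add up to an even number. The density of the cone is everywhere at most $\Theta(x)<2$. So all multiplicities equal one, and exactly two edges meet at each vertex. The link is therefore a disjoint union of great circles, hence a single one, and $\Theta(x)=1$.

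Any Hausdorff limit of a subsequence of $\Gamma_k$ is connected and contains $\Gamma$. At each of its points outside $\Gamma$ a definite amount of $\int H_k^2$ concentrates, by \eqref{eq:mono}. There are only finitely many such points, and by connectedness there are none. Thus $\Gamma$ is a closed connected embedded surface, and $S_*=S_\Gamma$.

Any $L^1$ limit of $\chi_k$ is constant on the two components of $\R^3\setminus\Gamma$, vanishes on the unbounded one, and is not zero. It therefore equals $\chi$. A subsequence of $\vartheta_kS_k$ converges, and by \cite[Theorem 2.34]{AFP} and \eqref{eq:sigma} its limit is $\vartheta S$ with $\psi(\vartheta)\in L^1(S)$.

For $R$-regular states the bounds on area and curvature in open balls pass to the limit. Then \eqref{eq:mono} gives $\Theta<2$, and \eqref{eq:lsc} gives the remaining inequality.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $(\Gamma,\vartheta)$ be a state.
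\begin{enumerate}
\item It is strictly $R$-regular for some $R>0$.
\item If it is strictly $R$-regular, so is eventually every sequence of states that converges to it in energy.
\item It is the limit in energy of smooth states.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Near each point, Proposition \ref{prop:gmt}(3) applies with $\delta_1$ as small as we like. By compactness, $S(\overline B_R(x))/(\pi R^2)\to1$ uniformly on $\Gamma$ as $R\to0$. Moreover $(1+e)S$ has no atoms.

(2) By \eqref{eq:lsc} and the convergence of the total energies, $e_kS_k\wto eS$. Now use that $\limsup\nu_k(\overline B_R(x_k))\le\nu(\overline B_R(x))$ whenever $\nu_k\wto\nu$ and $x_k\to x$.

(3) We argue as in \cite{KLi}. The transition maps between conformal charts are holomorphic or antiholomorphic. They make $\Gamma$ a smooth manifold, on which the inclusion $\iota$ belongs to $W^{2,2}\cap W^{1,\infty}$. Mollify $\iota$ in finitely many charts and glue by a partition of unity. The resulting maps $\iota_k$ converge to $\iota$ in $W^{2,2}$ and are uniformly Lipschitz. By the Poincar\'e inequality the mean oscillation of $\nabla\iota$ on small discs tends to zero uniformly. Hence $\nabla\iota_k$ is uniformly close to the essential range of $\nabla\iota$, which is a compact set of matrices of rank two.

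So the $\iota_k$ are immersions, their area elements converge boundedly in measure, and $H_k\to H$ in $L^2$. By (1) and \eqref{eq:mono}, their image varifolds have density less than two for large $k$. They are therefore embeddings. Finally truncate $\vartheta$ to $[1/j,j]$, smooth it, and take a diagonal sequence.
\end{proof}

\subsection{Estimates for regular surfaces}
For the rest of this section $(\Gamma,\vartheta)$ is smooth and $R$-regular. Put $r_0=R/200$. Take a maximal $r_0$-separated set of points $x_i\in\Gamma$, with charts $\eta_i$, and let $\Gamma_i=\Gamma\cap B_{r_0}(x_i)$. The $\Gamma_i$ cover $\Gamma$, their number is at most $CR^{-2}|\Gamma|$, and the balls $B_R(x_i)$ overlap at most $C$ times. Also $S(B_r(x))\simeq r^2$ for $x\in\Gamma$ and $r\le R/4$. We define
\[
N=1+[H]_s,\qquad\Rc=\int\big(\kappa|\nabla_\Gamma H|^2+\psi''(\vartheta)|\nabla_\Gamma\vartheta|^2\big)dS,
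\]
and measure the deviation from flatness by the symmetric function
\[
\omega(x,y)=|n(x)-n(y)|+\frac{|n(x)\cdot(x-y)|+|n(y)\cdot(x-y)|}{|x-y|}.
\]
Fix a radial function $0\le a\in C_c^\infty(B_1)$ that is a positive constant on $B_{1/2}$ and has integral one over planes through the origin. Set $a_r=r^{-2}a(\cdot/r)$ and $\alpha_r=a_r*S$.

\begin{lemma}\label{lem:geo}
The following hold for $x,y\in\Gamma$ and $r\le4r_0$.
\begin{enumerate}
\item There is a function $G\ge|A|$ with $\|G\|_{L^2(\Gamma_i)}\le C\delta_1$ and
\[
\sup_{y\in\Gamma\cap B_r(x)}|n(x)\cdot(y-x)|+\int_{B_r(x)}\Big(\frac{\omega(x,y)}r+|A(y)|\Big)dS_y\le r^2G(x).
\]
\item There are numbers $N_i$ with $\sum N_i^2\le CN^2+C_*$ such that for $x\in\Gamma_i$
\[
\big\|1+|A|\big\|_{L^{p_s}(\Gamma_i)}^2+\int_{B_{r_0}(x)}\Big(\frac{|A(y)|^2}{|x-y|^{2s}}+\frac{\omega(x,y)^2}{|x-y|^{2+2s}}\Big)dS_y\le CN_i^2 .
\]
\item We have $\|\nabla^2\eta_i\|_{H^s(D_{R/4})}+[A]_s+\|A\|_{p_s}\le C_*N$, and
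\[
\omega(x,y)\le C_*N|x-y|^s,\qquad|\alpha_r(x)-1|\le\min\{C\delta_1,\,C_*Nr^s\}.
\]
\item $\displaystyle\int\big(|A|^4+\vartheta^{2\gamma}+\vartheta^{-2\gamma}\big)dS\le C\delta_0\Rc+CR^{-4}|\Gamma|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in a chart $\eta=\eta_i$. There $|\nabla(n\circ\eta)|+|A\circ\eta|\le C|\nabla^2\eta|$, and
\begin{equation}\label{eq:chart}
\Delta\eta=\pm(H\circ\eta)\,\partial_1\eta\times\partial_2\eta .
\end{equation}

(1) Let $M$ be the maximal function of $|\nabla^2\eta|$, extended by zero. The mean of $|\nabla\eta-\nabla\eta(z)|$ over $D_{2r}(z)$ is at most $CrM(z)$. In two dimensions $W^{2,1}\subset L^\infty$, and so
\[
|\eta(z')-\eta(z)-\nabla\eta(z)(z'-z)|\le Cr^2M(z)\qquad\text{for }z'\in D_{2r}(z).
\]
Thus $CM\circ\eta_i^{-1}$ has the required properties on $\Gamma_i$. Where several $\Gamma_i$ overlap, take the minimum.

(2), (3) Let $N_i$ be $R^{-s}$ plus the $H^s$ seminorm of $\nabla^2\eta_i$ on $D_{R/4}$. Functions in $W^{1,2}\cap L^\infty$ are multipliers on $H^s$ in two dimensions. So \eqref{eq:chart} and interior regularity give
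\[
N_i\le C[H\circ\eta_i]_{H^s(D_{R/2})}+CR^{-s},
\]
with $C$ independent of $R$ by scaling. Summing the squares gives $\sum N_i^2\le CN^2+C_*$. The Sobolev, Morrey and fractional Hardy inequalities on $D_{R/4}$ yield
\[
\|\nabla^2\eta\|_{L^{p_s}}+[\nabla\eta]_{C^{0,s}}+\sup_z\big\||\cdot-z|^{-s}\nabla^2\eta\big\|_{L^2}\le CN_i .
\]
For the term with $\omega^2$ we use Hardy's inequality
\[
\int_0^L|g|^2t^{-1-2b}\,dt\le b^{-2}\int_0^L|g'|^2t^{1-2b}\,dt,\qquad g(0)=0,\quad b>0,
\]
along rays from $\eta^{-1}(x)$. Apply it with $b=s$ to $n\circ\eta-n(x)$. Then apply it with $b=1+s$ to $n(x)\cdot(\eta-x)$, whose gradient is at most $C|n\circ\eta-n(x)|$. This proves (2).

The tensor $A\circ\eta$ is the product of $\nabla^2\eta$ with a smooth function of $\nabla\eta$, which is again a multiplier. This bounds $[A]_s$. The bound on $\omega$ follows from that on $[\nabla\eta]_{C^{0,s}}$. On a disc of radius $2r$, the map $\eta$ scales lengths and areas like a similarity, up to a relative error $C\min\{\delta_1,N_ir^s\}$. This gives the bound on $\alpha_r$.

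(4) By \eqref{eq:chart}, $\int_{D_{R/4}}|\nabla^2\eta|^4\le C\int_{D_{R/2}}|H\circ\eta|^4+CR^{-2}$. Apply Ladyzhenskaya's inequality on $D_{R/2}$ to $H$ and to $\vartheta^{\pm\gamma/2}$. Their squared $L^2$ norms there are at most $C\delta_0$, and $|\nabla\vartheta^{\pm\gamma/2}|^2\le C\psi''|\nabla\vartheta|^2$. Then sum over $i$.
\end{proof}

\subsection{A multiplier for the curvature}
Let $\zeta\in C_c^\infty(B_1)$ be radial and equal to one on $B_{1/2}$. For $0<\delta<r_0/2$ define
\begin{equation}\label{eq:phi}
k(z)=|z|^{2-2s}\,\zeta(z/r_0)\,\big(1-\zeta(z/\delta)\big),\qquad K=\nabla^2k-(\Delta k)I,\qquad\phi=K*(\bH S).
\end{equation}
The columns of $K$ are solenoidal, so $\phi\in\D$. Moreover $|\nabla^jK(z)|\le C_j|z|^{-2s-j}$, uniformly in $\delta$ and $r_0$. If $\Gamma$ is an almost flat graph, $\phi\cdot n$ behaves like $(-\Delta)^s$ applied to its height.

\begin{proposition}\label{prop:normal}
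We have
\[
\E'[\phi]\ge cN^2-C_*(1+\delta\Rc),\qquad\|\phi\|_{L^\infty(\R^3)}+\|\nabla\phi\|_{L^2(\R^3)}+\|\nabla\phi\|_4\le C_* .
\]
\end{proposition}

\begin{proof}
\emph{Step 1} (a bound for the errors). Set
\[
\Lambda(x)=\int_{B_{r_0}(x)}\Big(\frac{\omega(x,y)}{|x-y|^{2+2s}}+\frac{|A(y)|}{|x-y|^{1+2s}}\Big)dS_y .
\]
We use Lemma \ref{lem:geo}(1) together with $\omega\le4$ and $\int_{B_r(x)}|A|\,dS\le Cr$. A dyadic annulus of radius $r$ then contributes at most $Cr^{-2s}\min\{1,rG(x)\}$. Hence $\Lambda\le CG^{2s}$. Since $2/p_s+s=1$, H\"older's inequality on each $\Gamma_i$ gives
\begin{equation}\label{eq:Lambda}
\int(1+|A|)^2\Lambda\,dS\le C\delta_1^{2s}\sum_iN_i^2\le C\delta_1^{2s}N^2+C_* .
\end{equation}
On $\Gamma$ we have $|\nabla\phi|\le C\Lambda$. So \eqref{eq:Lambda} controls $\int Q:\nabla\phi\,dS$, and $\|\nabla\phi\|_4\le C_*$ because $8s<2$. Further, $K(x-\cdot)$ is bounded in $L^2(S)$, and $\nabla K$ is bounded in $L^2(\R^3)$ because $2+4s<3$. This gives the other two bounds on $\phi$.

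\emph{Step 2} (the kernel on a plane). Let $\nu$ be a unit vector, $P_\nu=I-\nu\otimes\nu$ and $\Delta'=P_\nu:\nabla^2$. Then $\nu\cdot K\nu=-\Delta'k$. Also $P_\nu K\nu=P_\nu\nabla\partial_\nu k$ vanishes on $\nu^\perp$. So for $z\perp\nu$
\[
\nu\cdot(P_\nu:\nabla^2K)(z)\,\nu=-\ell(|z|),\qquad P_\nu:\nabla(K\nu)(z)=0,
\]
where $\ell$ is the planar bi-Laplacian of $k$. We have $|\ell(r)|\le Cr^{-2-2s}$, and
\[
\ell(r)=16s^2(1-s)^2\,r^{-2-2s}\qquad\text{for }\delta\le r\le r_0/2 .
\]
For $x,y\in\Gamma$ there is a unit vector $\nu\perp x-y$ within distance $C\omega(x,y)$ of both $n(x)$ and $n(y)$. Writing the points as subscripts, we obtain
\begin{align}
\big|n_y\cdot\big(P_x:\nabla^2K\big)(x-y)\,n_y+\ell(|x-y|)\big|&\le C\omega(x,y)|x-y|^{-2-2s},\label{eq:K1}\\
\big|P_x:\nabla(Kn_y)(x-y)\big|&\le C\omega(x,y)|x-y|^{-1-2s}.\label{eq:K2}
\end{align}

\emph{Step 3} (the leading term). Let $L(x,y)=(P_x:\nabla^2K+\bH_x\cdot\nabla K)(x-y)$. This is the surface Laplacian in $x$ of $K(x-y)$, so $\int L(x,y)\,dS_x=0$. Therefore
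\[
\int\bH\cdot\Delta_\Gamma\phi\,dS=\iint(\bH_x-\bH_y)\cdot L(x,y)\,\bH_y\,dS_x\,dS_y .
\]
Insert $\bH_x-\bH_y=(H_x-H_y)n_y+H_x(n_x-n_y)$ and use \eqref{eq:K1}. The integrand equals $-\ell\,(H_x-H_y)H_y$, up to an error that is supported in $|x-y|<r_0$ and bounded by
\[
C\frac{(H_x^2+H_y^2)\,\omega(x,y)}{|x-y|^{2+2s}}+C\frac{H_x^2|H_y|+H_y^2|H_x|}{|x-y|^{1+2s}} .
\]
The integral of the error is at most $C\int H^2\Lambda\,dS$. Symmetrizing the main part gives
\[
\frac12\iint\ell(|x-y|)(H_x-H_y)^2\,dS_x\,dS_y\ge c[H]_s^2-C\delta^{2-2s}\|\nabla_\Gamma H\|_2^2-C_* .
\]
The two negative terms account for the regions $|x-y|<\delta$ and $|x-y|>r_0/2$.

\emph{Step 4} (the tension). By \eqref{eq:K2}, the Cauchy--Schwarz inequality and Lemma \ref{lem:geo}(2),
\[
|\dv_\Gamma\phi(x)|\le C\int_{B_{r_0}(x)}\frac{\omega(x,y)}{|x-y|^{1+s}}\,\frac{|H(y)|}{|x-y|^s}\,dS_y\le CN_i^2\qquad\text{for }x\in\Gamma_i .
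\]
Since $\int_{\Gamma_i}|\sigma|\,dS\le C\delta_0$, we get $\int|\sigma\dv_\Gamma\phi|\,dS\le C\delta_0N^2+C_*$. For small $\delta_0$, this term and \eqref{eq:Lambda} are absorbed by the leading one.
\end{proof}

\subsection{A multiplier for the density}
Write $a(z)=b''(|z|^2/2)$, where $b$ is smooth and vanishes on $[1/2,\infty)$. Let $\tilde k(z)=b(|z|^2/2)$. For $\nu\in\R^3$ put
\[
\Psi(z,\nu)=\nabla\partial_\nu^2\tilde k(z)-\nu\,\partial_\nu\Delta\tilde k(z).
\]
This field is solenoidal in $z$, supported in $B_1$, and homogeneous of degree two in $\nu$. If $|\nu|=1$, then $\partial_\nu^2\tilde k=b'(|z|^2/2)$ on $\nu^\perp$, and $\tilde k$ is even in $z\cdot\nu$. Hence
\begin{equation}\label{eq:Psi}
\nu\cdot\Psi=0,\qquad P_\nu:\nabla\Psi=2a+z\cdot\nabla a\qquad\text{for }|\nu|=1,\ z\perp\nu .
\end{equation}
Observe that $r^{-2}(2a+z\cdot\nabla a)(\cdot/r)=-r\partial_ra_r$. For $0<r\le r_0$ define $n_r=a_r*(nS)$ and
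\begin{equation}\label{eq:phir}
w_y(x)=\frac1r\Psi\Big(\frac{x-y}r,n_r(y)\Big),\qquad\phi_r=\int w_y\,\vartheta(y)\,dS_y\in\D .
\end{equation}
We also set
\[
\lambda=r^{-2/\gamma},\qquad I(r)=\iint a_r(x-y)\,\sigma_x\vartheta_y\,dS_x\,dS_y,\qquad I(0)=\int\sigma\vartheta\,dS .
\]
We have $|n_r|+r|\nabla n_r|\le C$ and $|\nabla^jw_y|\le C_jr^{-1-j}$. H\"older's inequality gives
\begin{equation}\label{eq:lambda}
r^{-2}\int_{B_r(x)}\vartheta\,dS+\Big(r^{-2}\int_{B_r(x)}\vartheta^2\,dS\Big)^{1/2}\le C\lambda\qquad\text{for all }x\in\R^3 .
\end{equation}

\begin{proposition}\label{prop:tangential}
For $0<r\le r_0$,
\begin{gather*}
\big|\E'[\phi_r]+rI'(r)\big|\le C_*Nr^s\lambda,\\
\|\phi_r\|_{L^\infty(\R^3)}+\|\nabla\phi_r\|_{L^2(\R^3)}\le C_*r^{1/2}\lambda,\qquad\|\nabla\phi_r\|_4\le C_*\lambda .
\end{gather*}
\end{proposition}

\begin{proof}
By \eqref{eq:lambda}, $|\phi_r|\le Cr\lambda$ and $|\nabla\phi_r|\le C\lambda$. The support of $\phi_r$ has volume at most $C_*r$. This proves the second line.

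Let $\beta=Nr^s$. For $x,y\in\Gamma$ with $|x-y|<r$, put $z=(x-y)/r$. Lemma \ref{lem:geo}(3) gives $|n_r(y)-n(x)|+|z\cdot n(x)|\le C_*\beta$. By \eqref{eq:Psi},
\[
|\dv_\Gamma w_y(x)+r\partial_ra_r(x-y)|\le C_*\beta r^{-2}.
\]
With \eqref{eq:lambda} and $\|\sigma\|_1\le C_*$ we obtain $|\int\sigma\dv_\Gamma\phi_r\,dS+rI'(r)|\le C_*\beta\lambda$.

It remains to show that the bending terms are small. Fix $y$, and denote means over $\Gamma\cap B_r(y)$ by $\langle\cdot\rangle$. By \eqref{eq:ibp},
\[
\Big|\int\nabla_\Gamma w_y\,dS\Big|\le\frac Cr\int_{B_r(y)}|H|\,dS\le Cr^s\|H\|_{p_s}\le C_*\beta .
\]
So every tangential tensor field $B$ satisfies
\begin{equation}\label{eq:B}
\Big|\int B:\nabla w_y\,dS\Big|\le C\big\langle|B-\langle B\rangle|\big\rangle+C_*\beta\langle|B|\rangle .
\end{equation}
Next, $n(x)\cdot(P(x):\nabla^2\Psi)(z,\nu)$ vanishes when $z\perp n(x)$ and $\nu$ is parallel to $n(x)$, by \eqref{eq:Psi}. Lemma \ref{lem:geo}(1) gives $|z\cdot n(x)|+|n_r(y)-\alpha_r(y)n(x)|\le CrG(x)$. As also $|H|\le CG$, we find $|n\cdot\Delta_\Gamma w_y|\le Cr^{-2}G$. Now write
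\[
\int\bH\cdot\Delta_\Gamma w_y\,dS=\int(H-\langle H\rangle)\,n\cdot\Delta_\Gamma w_y\,dS+\langle H\rangle\int A:\nabla w_y\,dS,
\]
and apply \eqref{eq:B} to $A$ and to $Q$. For $x,x'\in\Gamma\cap B_r(y)$ we have
\[
|Q_x-Q_{x'}|\le C(1+|A_x|+|A_{x'}|)\,|A_x-A_{x'}|+C_*\beta(1+|A_x|)^2 .
\]
Altogether,
\[
\Big|\int(\kappa\bH\cdot\Delta_\Gamma w_y+Q:\nabla w_y)\,dS\Big|\le C\big\langle(1+G)^2\big\rangle^{1/2}\big\langle|A-\langle A\rangle|^2\big\rangle^{1/2}+C_*\beta\big\langle(1+G)^2\big\rangle .
\]
We integrate this against $\vartheta(y)\,dS_y$. By Fubini's theorem and \eqref{eq:lambda},
\[
\int\big\langle(1+G)^2\big\rangle\,\vartheta\,dS\le C_*\lambda,\qquad\int\big\langle|A-\langle A\rangle|^2\big\rangle\,\vartheta\,dS\le C\lambda r^{2s}[A]_s^2\le C_*\lambda\beta^2 .
\]
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

Since $\sigma$ is a decreasing function of $\vartheta$, symmetrization shows that
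\[
\Xi(r):=\frac12\iint a_r(x-y)\,|\sigma_x-\sigma_y|\,|\vartheta_x-\vartheta_y|\,dS_x\,dS_y=I(r)-\int\sigma\vartheta\,\alpha_r\,dS .
\]
This quantity controls oscillations of the density and concentrations of the tension.

\begin{lemma}\label{lem:Xi}
Let $0<r\le r_0$, and let $U_r\subset\Gamma$ be the set where $\vartheta\notin[1/(2\lambda),2\lambda]$. Then
\[
\|\osc_{r/2}\vartheta\|_2^2+\lambda^{-1}\int_{U_r}|\sigma|\,dS\le C\,\Xi(r),\qquad\Xi(r)\le2\big(I(r)-I(0)\big)+C_*Nr^s\lambda .
\]
\end{lemma}

\begin{proof}
The bound on the oscillation follows from $-\sigma'\ge c$. In $B_r(x)$, the set where $\vartheta\notin[1/\lambda,\lambda]$ has area at most $C\delta_0\lambda^{-\gamma}=C\delta_0r^2$. So its complement has measure at least $1/2$ with respect to $a_r(x-\cdot)S$. For $y$ in this complement and $x\in U_r$, \eqref{eq:sigma} gives
\[
|\sigma_x-\sigma_y|\ge c|\sigma_x|,\qquad|\vartheta_x-\vartheta_y|\ge c(\vartheta_x+\lambda^{-1}).
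\]
Thus $\int_{U_r}|\sigma|(\vartheta+\lambda^{-1})\,dS\le C\,\Xi(r)$. We use the two bounds on $\alpha_r-1$ from Lemma \ref{lem:geo}(3), the first on $U_r$ and the second outside. This gives
\[
\int|\sigma|\,\vartheta\,|\alpha_r-1|\,dS\le C\delta_1\Xi(r)+C_*Nr^s\lambda ,
\]
and we may assume $C\delta_1\le1/2$.
\end{proof}

\section{An intermediate, relaxed model}\label{sec:relax}

We approximate the velocity in a finite-dimensional space. Such a velocity cannot control the shell at the finest scales. For these we add a slow motion by mean curvature (compare \cite{LST}) and a slow diffusion of the density.

Fix data of finite energy, and $R$ such that $(\Gamma_0,\vartheta_0)$ is strictly $R$-regular. From now on $C_*$ may depend on the data, but not on the small parameter $h>0$. By Lemma \ref{lem:stable} there are smooth, strictly $R$-regular states $(\Gamma_0^h,\vartheta_0^h)$ that converge in energy to $(\Gamma_0,\vartheta_0)$ as $h\to0$. A diagonal argument gives $u_0^h\in\D$ with
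\[
\int|u_0^h|^2dm_0^h\to\int|u_0|^2dm_0,\qquad\int u_0^h\cdot q\,dm_0^h\to\int u_0\cdot q\,dm_0\quad\text{for all }q\in\D .
\]
By Rellich's theorem there is a finite-dimensional space $X_h\subset\D$ containing $u_0^h$ whose $H^4$-orthogonal projection $\Pi_h$ satisfies
\begin{equation}\label{eq:proj}
\|q-\Pi_hq\|_{H^4}\le h^{41}\|q\|_{H^5}\quad\text{for all }q\in\D\text{ supported in }\{|x|\le1/h,\ \dist(x,\partial\Omega)\ge h\}.
\end{equation}

\begin{definition}
A \emph{relaxed solution} on $[0,T]$ consists of smooth states $(\Gamma(t),\vartheta(t))$, continuously differentiable in time, and of $u\in H^1(0,T;X_h)$. The surface moves with the velocity $v=u+h\bH$. With a dot for the derivative along $v$, we require
\begin{equation}\label{eq:relax}
\dot\vartheta+\vartheta\dv_\Gamma v=h\Delta_\Gamma\vartheta,\qquad\frac d{dt}\int u\cdot q\,dm+\E'[q]=\F[q]
\end{equation}
for all $q\in H^1(0,T;X_h)$, where
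\begin{align*}
\F[q]={}&\int\big(\rho u\cdot(\partial_tq+u\cdot\nabla q)+\rho f\cdot q-2\mu\varepsilon(u):\nabla q\big)\,dx\\
&+\int u\cdot\Big(\rho_s\vartheta\,\dot q-h\rho_s(\nabla_\Gamma\vartheta\cdot\nabla)q+\frac h2(\rho_--\rho_+)Hq\Big)dS .
\end{align*}
\end{definition}

Relaxed solutions satisfy, for all smooth $\varphi$,
\begin{equation}\label{eq:transport}
\begin{aligned}
\frac d{dt}\int\chi\varphi\,dx&=\int\chi(\partial_t\varphi+u\cdot\nabla\varphi)\,dx+h\int H\varphi\,dS,\\
\frac d{dt}\int\vartheta\varphi\,dS&=\int(\vartheta\dot\varphi-h\nabla_\Gamma\vartheta\cdot\nabla\varphi)\,dS .
\end{aligned}
\end{equation}

\begin{theorem}\label{thm:relax}
There is $T_0\in(0,1]$ such that for all small $h$ there is an $R$-regular relaxed solution on $[0,T_0]$ with initial data $(\Gamma_0^h,\vartheta_0^h,u_0^h)$.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:relax}, Step 1: Uniform estimates}
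Consider a relaxed solution that is $R$-regular on $[0,T]$, with $T\le1$. Take $q=u$ in \eqref{eq:relax} and $\varphi=|u|^2/2$ in \eqref{eq:transport}. Since $\frac d{dt}\E=\E'[v]-h\int\psi''|\nabla_\Gamma\vartheta|^2dS$, we get
\[
\frac{dE}{dt}+\int2\mu|\varepsilon(u)|^2dx=\int\rho f\cdot u\,dx+h\,\E'[\bH]-h\int\psi''|\nabla_\Gamma\vartheta|^2dS .
\]
By \eqref{eq:var} and Lemma \ref{lem:geo}(4),
\[
\E'[\bH]=-\int\big(\kappa|\nabla_\Gamma\bH|^2+H\,Q:A+\sigma H^2\big)dS\le-\kappa\|\nabla_\Gamma H\|_2^2+C\delta_0\Rc+CR^{-4}|\Gamma| .
\]
We may assume $C\delta_0\le1/2$. The mass is conserved, so $|\Gamma|\le C(\int\vartheta_0^h\,dS+E)$. Gronwall's lemma now gives $E\le C_*$ and
\begin{equation}\label{eq:energyh}
E(t)+\int_0^t\Big(\int2\mu|\varepsilon(u)|^2dx+\frac h2\Rc\Big)dt'\le E(0)+\int_0^t\!\!\int\rho f\cdot u\,dx\,dt'+C_*h .
\end{equation}
Put $Y=1+\|f\|_{L^2}+\|u\|_{H^1}+(h\Rc)^{1/2}$. Korn's inequality, \eqref{eq:trace} and $\|\nabla_\Gamma\bH\|_2^2\le C_*(1+\Rc)$ show that
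\begin{equation}\label{eq:Y}
\begin{gathered}
\int_0^TY^2dt\le C_*,\qquad\|\sqrt\rho\,u\|_{L^2\cap L^6(\Omega)}+\|\mu\varepsilon(u)\|_{L^2(\Omega)}\le C_*Y,\\
\|u\|_4+\|v\|_2+h^{1/2}\|\nabla_\Gamma\vartheta\|_2+\sup_{r\le4r_0}r^{-1/2}\|\osc_rv\|_2\le C_*Y .
\end{gathered}
\end{equation}
By \eqref{eq:transport}, the enclosed volume changes by at most $C_*h$ and its barycentre stays bounded. So the $r_0$-neighbourhoods of all surfaces lie in one compact subset of $\Omega$.

Each term of the momentum equation, integrated in time, is bounded by $C_*(\|q\|_{L^\infty H^4}+\|\partial_tq\|_{L^2H^4})$. Let $q$ take values in $\D$ and have support in a fixed compact subset of $\Omega$. For small $h$ we test with $\Pi_hq$, and \eqref{eq:proj} gives
\begin{equation}\label{eq:almost}
\Big|\Big[\int u\cdot q\,dm\Big]_{t_1}^{t_2}+\int_{t_1}^{t_2}\big(\E'[q]-\F[q]\big)dt\Big|\le C_*h^{41}\big(\|q\|_{L^\infty H^5}+\|\partial_tq\|_{L^2H^5}\big).
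\end{equation}
In particular, for fixed time-independent $\varphi$ and $q\in\D$,
\begin{equation}\label{eq:equi}
\Big|\Big[\int\chi\varphi\,dx\Big]_{t_1}^{t_2}\Big|+\Big|\Big[\int\vartheta\varphi\,dS\Big]_{t_1}^{t_2}\Big|+\Big|\Big[\int u\cdot q\,dm\Big]_{t_1}^{t_2}\Big|\le C_*(\varphi,q)\big(|t_2-t_1|^{1/2}+h^{1/2}\big).
\end{equation}

\subsection{Proof of Theorem \ref{thm:relax}, Step 2: Existence for fixed $h$}
Local existence is a routine fixed point argument. Let $\bar u$ lie in a ball of $C^{1/4}([0,T];X_h)$, with the right initial value. Write $\Gamma(t)$ as a normal graph over $\Gamma(0)$. Prescribing the normal velocity $hH+\bar u\cdot n$ gives a scalar quasilinear parabolic equation. It has a unique solution for a short time, with bounds on all spatial derivatives \cite{LSU}. The equation for $\vartheta$ is then linear and parabolic, and preserves positivity.

Finally we solve the second equation of \eqref{eq:relax} for $u$, with time-independent $q$ and with $\bar u$ inserted in $\F$. The mass matrix is positive definite, so $u$ is bounded in $H^1(0,T;X_h)\subset C^{1/2}$. For small $T$ the map $\bar u\mapsto u$ is a compact continuous self-map of the ball, and Schauder's theorem applies.

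Take a maximal strictly $R$-regular solution on an interval $[0,T_h)$, $T_h\le1$. We claim that it extends smoothly to $T_h$. By Step 1, all spatial derivatives of $u$ are bounded and $\int_0^{T_h}\|A\|_4^4\,dt<\infty$, with bounds depending on $h$. From $\dot H=h(\Delta_\Gamma H+|A|^2H)+n\cdot\Delta_\Gamma u-2A:\nabla u$ we obtain
\[
\frac d{dt}\|H^2\|_2^2+3h\|\nabla_\Gamma H^2\|_2^2\le4h\|A\|_4^2\,\|H^2\|_4^2+C_h\big(1+\|A\|_4^4\big).
\]
The inequalities of Ladyzhenskaya and Gronwall bound $\|H\|_4$ up to time $T_h$. By \eqref{eq:chart} the surfaces are then uniformly of class $C^{1,1/2}$.

By \eqref{eq:transport}, $\chi(t)$ has a limit as $t\uparrow T_h$. So by Lemma \ref{lem:compact}, $\Gamma(t)$ converges to an embedded surface in Hausdorff distance, and hence in $C^1$. Near each point of the limit, and for $t$ near $T_h$, the surfaces are graphs over a fixed disc with bounded gradient. Interior parabolic estimates \cite{LSU} bound all their spatial derivatives. The limits of $\vartheta$ and $u$ follow from their equations. This proves the claim.

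By local existence and Lemma \ref{lem:stable}(2), either $T_h=1$, or the state at time $T_h$ is $R$-regular but not strictly so.

\subsection{Proof of Theorem \ref{thm:relax}, Step 3: A minimal time of regularity}
Suppose that $T_h\to0$ along a sequence $h\to0$. By \eqref{eq:equi} and Lemma \ref{lem:compact}, the states at time $T_h$ converge to $(\Gamma_0,\vartheta_0)$. Again by \eqref{eq:equi},
\[
\liminf_{h\to0}\frac12\int|u^h|^2dm^h\Big|_{t=T_h}\ge\sup_{q\in\D}\int\Big(u_0\cdot q-\frac12|q|^2\Big)dm_0=\frac12\int|u_0|^2dm_0 .
\]
On the other hand, \eqref{eq:energyh} gives $\limsup E^h(T_h)\le E(0)$. Together with \eqref{eq:lsc}, this shows that the states at time $T_h$ converge in energy. By Lemma \ref{lem:stable}(2) they are eventually strictly $R$-regular, a contradiction. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Estimates beyond the energy}
We insert the multipliers of Section \ref{sec:geo} into the relaxed equation. We take $\delta=h^4$ in \eqref{eq:phi} and $h^4\le r\le r_0$ in \eqref{eq:phir}.

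\begin{lemma}\label{lem:dt}
Along the solutions of Theorem \ref{thm:relax},
\[
\|\partial_t\phi\|_{L^{6/5}(\R^3)}+\|\dot\phi\|_2\le C_*Y,\qquad\|\partial_t\phi_r\|_{L^{6/5}(\R^3)}+\|\dot\phi_r\|_2\le C_*Y\big(r^{1/2}\lambda+h^{1/2}\big).
\]
\end{lemma}

\begin{proof}
For a fixed smooth field $w$ we have $\int\bH\cdot w\,dS=-\int P:\nabla w\,dS$. We differentiate along the normal motion, under which $n$ changes at the rate $-\nabla_\Gamma(v\cdot n)$, and integrate by parts:
\[
\frac d{dt}\int\bH\cdot w\,dS=\int(v\cdot n)\Big(H\dv_\Gamma w-P:(n\cdot\nabla)\nabla w+2\dv_\Gamma\big(P\varepsilon(w)n\big)\Big)dS .
\]
The bracket is at most $C(|\nabla^2w|+|A||\nabla w|)$. We apply this to the rows of $K(x-\cdot)$. If $\Gamma$ were translated with a constant velocity $\xi$, then $\phi$ would change at the rate $-\xi\cdot\nabla\phi$. Subtracting this case gives, for all $x,\xi\in\R^3$,
\[
|(\partial_t+\xi\cdot\nabla)\phi(x)|\le C\int_{B_{r_0}(x)}|v(y)-\xi|\Big(\frac1{|x-y|^{2+2s}}+\frac{|A(y)|}{|x-y|^{1+2s}}\Big)dS_y .
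\]
Because $s<1/4$, the function $|z|^{-2-2s}$ lies in $L^{6/5}(B_1)$. So the choice $\xi=0$ bounds $\|\partial_t\phi\|_{L^{6/5}}$ by $C\int|v|(1+|A|)\,dS\le C_*Y$. For $x\in\Gamma$, the choice $\xi=v(x)$ gives
\[
|\dot\phi(x)|\le C\sum_{r=2^{-j}r_0,\ j\ge0}r^{-2s}\osc_rv(x).
\]
By \eqref{eq:Y} and $2s<1/2$, the series has norm at most $C_*Y$ in $L^2(S)$.

For $\phi_r$, note that $n_r=-\nabla a_r*\chi$ and $(\partial_t+\xi\cdot\nabla)\chi=((v-\xi)\cdot n)S$. Hence
\[
|(\partial_t+\xi\cdot\nabla)n_r(y)|\le Cr^{-3}\int_{B_r(y)}|v-\xi|\,dS .
\]
The second identity in \eqref{eq:transport} and \eqref{eq:lambda} now give
\begin{align*}
|(\partial_t+\xi\cdot\nabla)\phi_r(x)|&\le\frac C{r^2}\int_{B_r(x)}\Big(\vartheta|v-\xi|+r\vartheta\,|(\partial_t+\xi\cdot\nabla)n_r|+h|\nabla_\Gamma\vartheta|\Big)dS\\
&\le C\lambda\Big(r^{-2}\int_{B_{2r}(x)}|v-\xi|^2dS\Big)^{1/2}+Ch\Big(r^{-2}\int_{B_r(x)}|\nabla_\Gamma\vartheta|^2dS\Big)^{1/2}.
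\end{align*}
With $\xi=0$ we get $\|\partial_t\phi_r\|_{L^2(\R^3)}\le Cr^{1/2}(\lambda\|v\|_2+h\|\nabla_\Gamma\vartheta\|_2)$. With $\xi=v(x)$ we get $\|\dot\phi_r\|_2\le C\lambda\|\osc_{2r}v\|_2+Ch\|\nabla_\Gamma\vartheta\|_2$. It remains to use \eqref{eq:Y}.
\end{proof}

\begin{proposition}\label{prop:apriori}
There is $\tau>0$ such that for all small $h$
\[
\int_0^{T_0}N^2\,dt\le C_*,\qquad\int_0^{T_0}\Xi(r)\,dt\le C_*r^{s-2/\gamma}\quad\text{for }h^\tau\le r\le r_0 .
\]
\end{proposition}

\begin{proof}
Let $q=\phi$ or $q=\phi_r$. The kernels are smooth at the scale $h^4$. So the formulas in the previous proof give the crude bounds $\|q\|_{H^5}\le C_*h^{-40}$ and $\|\partial_tq\|_{H^5}\le C_*h^{-40}Y$. The right-hand side of \eqref{eq:almost} is therefore at most $C_*h$.

Moreover $|\int u\cdot q\,dm|\le C_*\|q\|_{L^\infty}$. By \eqref{eq:Y} and $\|\vartheta u\|_2\le\|\vartheta\|_4\|u\|_4$,
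\[
|\F[q]|\le C_*Y^2\big(\|q\|_{L^\infty}+\|\nabla q\|_{L^2(\R^3)}+h^{1/2}\|\nabla q\|_4\big)+C_*Y\big(\|\partial_tq\|_{L^{6/5}(\R^3)}+\|\dot q\|_2\big).
\]
For $q=\phi$, Proposition \ref{prop:normal} and Lemma \ref{lem:dt} give $\int_0^{T_0}\E'[\phi]\,dt\le C_*$. Since $\delta\int_0^{T_0}\Rc\,dt\le C_*h^3$, the first claim follows.

For $q=\phi_r$, Proposition \ref{prop:tangential}, Lemma \ref{lem:dt} and the first claim give
\[
\Big|\int_0^{T_0}rI'(r)\,dt\Big|\le C_*(r^s+h^{1/2})\,r^{-2/\gamma}.
\]
We divide by $r$ and integrate from $\delta=h^4$ to obtain
\[
\Big|\int_0^{T_0}\big(I(r)-I(\delta)\big)dt\Big|\le C_*\big(r^{s-2/\gamma}+h^{1/2-8/\gamma}\big).
\]
The scales below $\delta$ are controlled by the relaxation. By Lemma \ref{lem:geo}(3) and (4),
\[
|I(\delta)-I(0)|\le\|\sigma\|_2\,\|a_\delta*(\vartheta S)-\vartheta\|_2\le C_*(1+\Rc)^{1/2}\big(\delta\Rc^{1/2}+N\delta^s\big).
\]
The time integral of this is at most $C_*(h^3+h^{4s-1/2})$. All powers of $h$ are positive, because $\gamma>16$ and $s>1/8$. For small $\tau$ and $r\ge h^\tau$ they are bounded by $r^{s-2/\gamma}$. Now apply Lemma \ref{lem:Xi}.
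\end{proof}

\subsection{Convergence of the equation}
By \eqref{eq:equi} there is a sequence $h\to0$ along which the three integrals in \eqref{eq:equi} converge for all $t\in[0,T_0]$ and all test functions. By Lemma \ref{lem:compact}, for each $t$ the states converge to an $R$-regular state $(\Gamma(t),\vartheta(t))$. No further subsequence is needed here, since a state is determined by $\chi$ and $\vartheta S$.

As $m^h(t)\wto m(t)$, the Riesz theorem gives a unique $u(t)\in\Hc(m(t))$ such that
\begin{equation}\label{eq:u}
\int u\cdot q\,dm=\lim_{h\to0}\int u^h\cdot q\,dm^h\quad\text{for all }q\in\D,\qquad\int|u|^2dm\le\liminf_{h\to0}\int|u^h|^2dm^h .
\end{equation}
We identify the nonlinear terms at fixed times, by an argument of the type used in \cite{RS}. Since $s>4/\gamma$, we can fix $s'\in(2/\gamma,\,s-2/\gamma)$. Put
\[
Z^h=Y^2+N^2+\sum_rr^{-s'}\Xi(r),
\]
where the sum runs over $r=2^{-j}r_0\ge h^\tau$ with $j\ge0$. By Proposition \ref{prop:apriori}, $\int_0^{T_0}Z^h\,dt\le C_*$.

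\begin{lemma}\label{lem:fixed}
Fix $t$, and a subsequence along which $Z^h(t)$ is bounded. Then $\Gamma(t)$ is of class $C^{1,s}$, the velocity $u(t)$ lies in $V$, and $u^h(t)\wto u(t)$ in $H^1$ along the subsequence. For fixed test functions, the time integrands of \eqref{eq:w1}--\eqref{eq:w3}, evaluated at time $t$ on the relaxed solutions, converge to those of the limit.
\end{lemma}

\begin{proof}
All limits will be identified, so we may pass to further subsequences. By Lemma \ref{lem:geo}(3) the charts $\eta_i^h$ are bounded in $H^{2+s}(D_{R/4})$. They converge in $W^{2,2}\cap C^1$ to conformal bi-Lipschitz charts $\eta_i\in C^{1,s}$ that cover $\Gamma(t)$. With a fixed partition of unity in $\R^3$ we can compute all surface integrals in these charts. There the normals and the area elements converge uniformly, and $A^h\to A$ strongly in $L^2$.

By Lemma \ref{lem:Xi}, for each $r=2^{-j}r_0$ and all small $h$,
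\[
\|\osc_{r/2}\vartheta^h\|_2^2\le Cr^{s'}Z^h,\qquad\int_{U_r^h}|\sigma(\vartheta^h)|\,dS\le Cr^{s'-2/\gamma}Z^h .
\]
The first bound shows that $\vartheta^h\circ\eta_i^h$ is precompact in $L^2_{loc}$. Its limit is $\vartheta\circ\eta_i$, because $\vartheta^hS^h\wto\vartheta S$. The second bound shows that $\sigma(\vartheta^h)$ is uniformly integrable. Hence $\sigma(\vartheta^h)\to\sigma(\vartheta)$ in $L^1_{loc}$ in the charts, and $\E'[q]$ converges.

Let $U\in V$ be a weak limit of $u^h(t)$ in $H^1$. The convergence is strong in $L^2_{loc}$. Apply the second inequality in \eqref{eq:trace} to $u^h-w$ and to $U-w$, with $w$ smooth and close to $U$ in $H^1$. This shows that $u^h\circ\eta_i^h\to U\circ\eta_i$ in $L^2$. These functions are bounded in $L^4$, and $\vartheta^h$ is bounded in $L^\gamma$. So all terms that contain the velocity converge, with $U$ in place of $u$. In particular $\int U\cdot q\,dm=\int u\cdot q\,dm$ for all $q\in\D$, by \eqref{eq:u}. Both fields lie in $\Hc(m(t))$, hence $U=u(t)$.
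\end{proof}

By Fatou's lemma, $\liminf Z^h(t)<\infty$ for almost every $t$. So $u(t)\in V$ and $\Gamma(t)\in C^{1,s}$ for almost every $t$.

Let $g^h(t)$ be one of the integrands in Lemma \ref{lem:fixed}, or the work $\int\rho^hf\cdot u^h\,dx$, and let $g(t)$ be the same expression for the limit. For each $L$ the lemma gives
\[
(g^h-g)\,\mathbf 1_{\{Z^h\le L\}}\to0\qquad\text{almost everywhere.}
\]
The set $\{Z^h>L\}$ has measure at most $C_*/L$, so $g^h\to g$ in measure. The elastic and the convective terms are bounded by the energy, and all others by a multiple of $Y$. Thus $g^h$ is bounded in $L^2(0,T_0)$ and converges in $L^1(0,T_0)$.

The terms of \eqref{eq:transport} and $\F$ that carry a factor $h$ are of order $h^{1/2}Y^2$. We can therefore pass to the limit in \eqref{eq:transport} and \eqref{eq:almost}, and obtain \eqref{eq:w1}--\eqref{eq:w3}. All limit quantities are measurable in time, being pointwise limits or limits in measure.

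For each $\epsilon>0$ and almost every $t$, Lemma \ref{lem:fixed} also gives
\[
\int2\mu|\varepsilon(u)|^2dx\le\liminf_{h\to0}\Big(\int2\mu^h|\varepsilon(u^h)|^2dx+\epsilon Z^h\Big).
\]
We integrate in time, use Fatou's lemma, and let $\epsilon\to0$. Together with \eqref{eq:lsc} and \eqref{eq:u}, this turns \eqref{eq:energyh} into \eqref{eq:energy}. So for all data of finite energy there is a weak solution on some interval $[0,T_0)$ that has property (2) of Theorem \ref{thm:main}.

\subsection{Continuation up to collision}\label{ssec:cont}
Order the weak solutions with the given data and with property (2) by extension. The union of a chain is again such a solution. So there is a maximal one, on some interval $[0,T)$.

Suppose that $T<\infty$. By \eqref{eq:energy}, the energy and the total dissipation are bounded on $[0,T)$. By \eqref{eq:w1} and \eqref{eq:w2}, the enclosed volume and the mass are constant, and the barycentre of $\Omega_-(t)$ stays bounded. Hence the areas are bounded and the surfaces stay in a bounded set. With \eqref{eq:trace}, all integrands in \eqref{eq:w1}--\eqref{eq:w3} are integrable up to $T$.

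If $T$ is not a collision time, Lemma \ref{lem:compact} gives times $t_k\uparrow T$ along which the states converge to a state $(\Gamma(T),\vartheta(T))$. By \eqref{eq:w3} the momenta $\int u\cdot q\,dm$ converge as $t\uparrow T$. They define $u(T)\in\Hc(m(T))$ as in \eqref{eq:u}. Then \eqref{eq:w1}--\eqref{eq:w3} hold at $t=T$, and so does \eqref{eq:energy}, by lower semicontinuity. We have obtained data of finite energy at time $T$. Attaching the local solution that starts from them contradicts maximality. This proves (1).

Under the assumptions of (3) we have $\int H^2dS\le2E(0)/\kappa<32\pi$ for all $t$. The bound passes to every varifold limit. By the Li--Yau inequality in \eqref{eq:LY}, such a limit has density less than two everywhere. There is no wall, so there is no collision time. \qed

\begin{remark}
The radius $R$ may decrease at a restart. The argument allows for a concentration of curvature at such a time, as long as the limit surface is embedded. The concentrated energy is then lost, in agreement with \eqref{eq:energy}. We do not claim that the genus is preserved at these times.
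\end{remark}

\section{Proof of Theorem \ref{thm:one}}\label{sec:one}

As in \cite{KSS}, we let the outer fluid disappear, with its density vanishing faster than its viscosity. We use the relaxed model with $\rho_+=h^2$ and $\mu_+=h$. The estimate \eqref{eq:energyh} is unchanged. The bound on $\|u\|_{H^1(\R^3)}$ is lost. It was used only for \eqref{eq:Y}, for the velocity in Lemma \ref{lem:fixed}, and for the integrability of the surface terms in Section \ref{ssec:cont}. We treat these three points in turn.

\subsubsection*{The uniform bounds}
For small $\delta_0$, an $R$-regular surface is Reifenberg flat with small constant at all scales below $R/4$ \cite[Section 2]{BZ}. Its charts are uniformly close to flat discs. So a normal segment through such a disc meets $\Gamma$ with odd intersection number, and its ends lie on different sides. Thus $\Omega_\pm$ are Reifenberg flat domains. By \cite{LMS} they are Jones domains, with constants that depend only on $R$.

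Since $\Omega_-$ is connected and has bounded diameter, it is a John domain with constant $C_*$. Korn's inequality on John domains \cite{DRS} and Jones' extension theorem \cite{Jones} give a field $\tilde u$ with
\[
\tilde u=u\ \text{ in }\Omega_-,\qquad\|\tilde u\|_{H^1(\R^3)}\le C_*\big(\|u\|_{L^2(\Omega_-)}+\|\varepsilon(u)\|_{L^2(\Omega_-)}\big).
\]
The trace of an $H^1$ function is its Lebesgue value $S$-almost everywhere, and $\Omega_-$ has positive lower density at each point of $\Gamma$. So the trace depends only on the restriction to $\Omega_-$. We redefine
\[
Y=1+\|f\|_{L^2}+\|\tilde u\|_{H^1}+\|\sqrt\mu\,\varepsilon(u)\|_{L^2}+(h\Rc)^{1/2}.
\]
We have $h\|u\|_{L^6(\R^3)}\le Ch\|\varepsilon(u)\|_{L^2(\R^3)}\le Ch^{1/2}Y$, and \eqref{eq:trace} applies to $\tilde u$. Hence \eqref{eq:Y} holds. Theorem \ref{thm:relax} and Proposition \ref{prop:apriori} follow as before.

\subsubsection*{The limit}
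For a fixed test function, the integrals over $\Omega_+$ in $\F$ are of order $h^{1/2}Y^2$. The momentum of the outer fluid against this test function is of order $h$, and the work of $f$ on it is of order $h\|f\|_{L^2}$. All these terms vanish in the limit.

In Lemma \ref{lem:fixed} we let $U$ be a weak $H^1$ limit of $\tilde u^h(t)$. It is solenoidal in $\Omega_-(t)$, and the integrals over $\Omega_-$ and $\Gamma$ converge as before. Cut off $U$ so that it is supported in a large ball $B$, without changing it near $\overline{\Omega_-}$. Then $\dv U$ has mean zero on the John domain $B\setminus\overline{\Omega_-}$. By \cite{DRS} it is the divergence of a field in $H^1_0(B\setminus\overline{\Omega_-})$. Subtracting this field gives an element of $V$ that agrees with $U$ on $\Omega_-$ and on $\Gamma$. So $U\in\Hc(m(t))$, and $U=u(t)$ in $L^2(m(t))$. The passage to the limit in the equations and in the energy inequality is now the same as in Section \ref{sec:proof}.

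\subsubsection*{The continuation}
Since $\rho_s>0$, the integrals $\int\vartheta|u|\,dS$ and $\int\vartheta|u|^2dS$ are bounded by the energy and the mass. All integrands are therefore integrable up to the final time, and Section \ref{ssec:cont} applies. \qed

\section{Outlook: Shear resistance and contact}\label{sec:outlook}

Several questions remain. The first concerns shells that resist in-plane shear, such as Koiter shells. The estimate \eqref{eq:K2} holds for the whole tangential part of $\nabla(Kn_y)$. So Proposition \ref{prop:normal} uses only that the membrane stress is tangential and locally small in $L^1$. What is missing is a substitute for Lemma \ref{lem:Xi}, which relies on the tension being a monotone function of a single scalar. The exponent $16$ in \eqref{eq:psi} also comes from this part of the proof, and we do not expect it to be optimal.

Second, our solutions describe the shell by its shape and its density. We do not construct a unique flow map of material points, and we do not address uniqueness of weak solutions.

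Finally, we do not know whether a collision can occur above the threshold $16\pi\kappa$. Near two touching sheets the multiplier \eqref{eq:phi} sees only the sum of their curvatures. A continuation past contact would therefore need a new idea.

\end{document}
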